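\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{maincorollary}{Corollary}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\tZ}{\widetilde Z}
\newcommand{\vep}{\varepsilon}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\vol}{\operatorname{vol}}

\begin{document}

\title[Griffiths singularities for random maps]{Griffiths singularities for random non-uniformly expanding maps}
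\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine where the quenched pressure of an i.i.d.\ composition of finitely many non-uniformly expanding maps is real analytic. Under the high temperature hypothesis of Stadlbauer, Suzuki and Varandas, or under expansion in average, the pressure is $C^\infty$ of Gevrey class $2$. For all noise strengths outside a set of Hausdorff dimension zero, its singular set is exactly the set of real accumulation points of the zeros of the partition functions of all finite words. Thus phase transitions of arbitrarily unlikely realizations survive as essential singularities, and the pressure can be nowhere analytic on an interval of temperatures. With the same kind of exceptional set, the method locates all singularities of the free energy of the pinning model with binary disorder. It also shows that the free energy of dilute Ising ferromagnets and spin glasses below the percolation threshold is nowhere analytic in the temperature throughout the Griffiths phase.
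\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic fact in the thermodynamic formalism of Sinai, Ruelle and Bowen is that uniformly hyperbolic systems have no phase transitions in the strongest sense: the pressure is a real analytic function of the potential \cite{Ru78}. Analyticity comes from the spectral gap of the transfer operator. It is the usual source of response formulas, of large deviation estimates and of the regularity of fractal dimensions. It persists for deterministic non-uniformly expanding maps at high temperature \cite{BCV}, and it is lost at transitions such as those of intermittent maps \cite{PS,BC}.

\smallskip
For random dynamical systems, the quenched pressure is known to be analytic when expansion is uniform over all realizations of the noise. See Ruelle \cite{Ru79}, Rugh \cite{Rugh}, and Mayer, Skorulski and Urba\'nski \cite{MSU}. The rest of the formalism has been carried much further. Khanin and Kifer \cite{KK} treated maps that expand in average. Stadlbauer, Suzuki and Varandas \cite{SSV} obtained a quenched spectral gap, and unique equilibrium states at high temperature, for systems in which no single map needs to be expanding (see also \cite{BR}). They proposed large deviations, limit theorems and linear response as the next questions. Limit theorems and first order response have since been proved for related classes \cite{Haf,DGS}. As far as we know, it has remained open whether the quenched spectral gap still makes the pressure analytic.

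\smallskip
Statistical mechanics suggests that it should not. Griffiths \cite{Gri} discovered that rare ordered regions make the magnetization of a dilute ferromagnet a non-analytic function of the magnetic field, at temperatures where the system is not ordered (see also \cite{Su}). Such singularities are expected in a wide range of disordered systems, but proofs are scarce. The singularities are too weak to be seen in any finite number of derivatives \cite{DKP}. Moreover, the free energy is an average over all rare regions, and one has to exclude cancellations between them. Griffiths did so with the Lee--Yang circle theorem, which is special to ferromagnets and to the field variable. For the disordered pinning model, which is the simplest random intermittent system, a singularity was predicted by Kafri and Mukamel \cite{KM} and proved in a simplified model by Giacomin and Greenblatt \cite{GG}. For the model itself, the results we know give smoothness \cite{GT} and Gevrey class $3$ \cite{GZ}, and leave analyticity undecided.

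\smallskip
Here we give a general method for excluding these cancellations, and we use it to find the singular set of the quenched pressure. The method treats the strength of the noise as a complex variable and needs no information on the position of the zeros. For all noise strengths outside a set of Hausdorff dimension zero, we prove that:
\begin{itemize}
\item[$\circ$] the pressure, which is always $C^\infty$, is analytic at a given temperature if and only if the partition functions of \emph{all} words have no zeros nearby;
\item[$\circ$] noise does not remove the Manneville--Pomeau transition, but turns it into an essential singularity;
\item[$\circ$] under the hypotheses of \cite{SSV}, the pressure can be nowhere analytic on an interval;
\item[$\circ$] the free energies of the binary pinning model, and of Ising ferromagnets and spin glasses diluted below the percolation threshold, are nowhere analytic in their Griffiths phases.
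\end{itemize}

The paper is organized as follows. Section~\ref{s.statements} contains the statements, Section~\ref{s.examples} the examples, and Section~\ref{s.prelim} three facts from complex analysis. In Section~\ref{s.cones} we prove that memory is lost exponentially fast in average. Sections~\ref{s.smooth}, \ref{s.griffiths} and~\ref{s.uniform} prove the main theorems. Two appendices, which can be read as results in statistical mechanics, deal with the pinning model (Theorem~\ref{thm:pinning}) and with dilute Ising models (Theorem~\ref{thm:Ising}).

\section{Setting and statement of the main results}\label{s.statements}

\subsection*{Random dynamical systems}

Let $f_0,\dots,f_k$ be $C^1$ local diffeomorphisms of a closed connected Riemannian manifold $M$. Consider potentials $\phi_i^t=\phi_i+t\psi_i$ with $\phi_i,\psi_i\in C^1(M,\R)$. When $\phi_i=0$, the parameter $t$ is the inverse temperature. The transfer operators
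\[
\cL_i g(x)=\cL_i(t)g(x)=\sum_{f_i(y)=x}e^{\phi_i^t(y)}g(y)
\]
act on $C^1(M,\C)$ and are entire functions of $t$. For a word $w=w_1\dots w_n$ in the letters $0,\dots,k$ we put $|w|=n$, $f_w=f_{w_n}\circ\dots\circ f_{w_1}$ and $\cL_w=\cL_{w_n}\cdots\cL_{w_1}$.

Fix positive numbers $q_1,\dots,q_k$ with sum $1$. The letters are chosen independently with law
\[
p(s)=(1-s,\,sq_1,\dots,\,sq_k),\qquad 0\leqslant s<1 .
\]
Every probability vector with positive entries has this form, and we call $s$ the \emph{noise strength}. Write $p(s)^w=\prod_jp_{w_j}(s)$, and let $\E$ denote the average over the words of a given length. The \emph{quenched pressure} is
\begin{equation}\label{eq:P}
P(t,s)=\lim_{n\to\infty}\frac1n\sum_{|w|=n}p(s)^w\log \tZ_w(t),
\qquad \tZ_w(t)=\int\cL_w(t)1\,d\vol .
\end{equation}
To state the hypotheses, set $\alpha_i=\max_y\|Df_i(y)^{-1}\|$ and
\[
\alpha_i^*(t)=e^{\max\phi_i^t-\min\phi_i^t}\bigl(1+\|D\phi_i^t\|_\infty\diam M\bigr)
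\max_x\frac1{\deg f_i}\sum_{f_i(y)=x}\|Df_i(y)^{-1}\| ,
\]
where $\deg f_i$ is the number of preimages of a point. Let $\cR$ be the set of $(t,s)\in\R\times[0,1)$ for which at least one of the following holds:
\begin{enumerate}
\item[(A)] $\sum_ip_i(s)\log\alpha_i<0$ and $\alpha_0<1$;
\item[(P)] $\sum_ip_i(s)\log\alpha_i^*(t)<0$ and $\alpha_0^*(t)<1$.
\end{enumerate}
Condition (A) is expansion in average \cite{KK}. Condition (P) is the hypothesis of the same name in \cite{SSV}, with their combinatorial factor replaced by the quantity that it serves to bound. It allows all the maps to be non-expanding. A negative average has a negative term, so the requirement on the letter $0$ is a matter of labelling.

The set $\cR$ is open in $\R\times[0,1)$, and it contains $\{t\}\times[0,s]$ whenever it contains $(t,s)$. On $\cR$ the limit \eqref{eq:P} exists and is the number $\int\log\lambda_\omega\,d\mathbb P$ of \cite{SSV}. It is the quenched topological pressure under (A) \cite{KK}, and under the hypotheses of \cite[Theorem C]{SSV}. We do not use these identifications.

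\subsection*{Partition functions}

Put $I=\{t:(t,0)\in\cR\}$. For $t\in I$ the operator $\cL_0(t)$ has a spectral gap (Proposition~\ref{prop:S}). Its leading eigenvalue $\lambda_t$, eigenfunction $h_t$ and eigenfunctional $\nu_t$, with $\nu_t(h_t)=1$, therefore extend holomorphically to complex $t$ near $I$. The \emph{partition function} of a word is
\[
Z_w(t)=\lambda_t^{-|w|}\,\nu_t\bigl(\cL_w(t)h_t\bigr).
\]
It is positive on $I$ and equals $1$ for the empty word. The \emph{Lee--Yang set} is
\[
\cZ=\{t_0\in I:\ \text{every complex neighborhood of $t_0$ contains a zero of some $Z_w$}\}.
\]
It is closed in $I$ and does not depend on the law of the noise.

\subsection*{Statement of the main results}

The first result says that there is no phase transition of finite order.

\begin{maintheorem}\label{thm:A}
On $\cR$ the pressure is real analytic in $s$ and $C^\infty$ in $t$. On each compact subset of $\cR$ there is a constant $C$ such that $|\partial_t^mP|\leqslant C^{m+1}(m!)^2$ for all $m\geqslant0$.
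\end{maintheorem}

The next theorem is the main one. Recall that a polar set is a set of zero logarithmic capacity, and that such a set has Hausdorff dimension zero.

\begin{maintheorem}\label{thm:B}
There is a polar set $\cE\subset[0,1)$ such that, for every $(t_0,s)\in\cR$:
\begin{enumerate}
\item if $t_0\notin\cZ$, then $P(\cdot,s)$ is real analytic at $t_0$;
\item if $t_0\in\cZ$ and $s\notin\cE$, then $P(\cdot,s)$ is not real analytic at $t_0$.
\end{enumerate}
\end{maintheorem}

For $s\notin\cE$ the singular set is therefore independent of the noise. To find a point in it, one only has to exhibit one sequence of words with a transition.

\begin{maincorollary}\label{cor}
\begin{enumerate}
\item Let $w^n$ be non-empty words such that $|w^n|^{-1}\log Z_{w^n}$ converges on a real neighborhood of $t_0\in I$. If the limit is not analytic at $t_0$, then $t_0\in\cZ$.
\item Let $u$ be a word for which $f_u$ is positively expansive. Then $\cZ$ contains every $t_0\in I$ at which the topological pressure of $f_u$, for the potential summed along $u$, is not analytic.
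\item Assume that $\alpha_0<1$ and that $f_1$ has an attractor, in the sense that $\overline{f_1(U)}\subset U$ for a non-empty open set $U$ which is not dense. Then $\cZ\neq\emptyset$ for some smooth potentials $t\psi_i$.
\end{enumerate}
\end{maincorollary}

The onset of the singularities can also be described without complex temperatures. For letters $i,j$ and a possibly empty word $u$, define
\begin{equation}\label{eq:Delta}
\Delta_{iuj}=\log\frac{Z_{iuj}\,Z_u}{Z_{iu}\,Z_{uj}},\qquad \Delta_i=\log Z_i .
\end{equation}
The number $\Delta_{iuj}$ measures the correlation between the two ends of the word. We say that \emph{memory is lost uniformly} at $t_0\in I$ if there are $C,c>0$ such that $|\Delta_w(t)|\leqslant Ce^{-c|w|}$ for all words $w$ and all real $t$ near $t_0$. This is the case if $\max_i\alpha_i<1$ or $\max_i\alpha_i^*(t_0)<1$.

\begin{maintheorem}\label{thm:C}
If memory is lost uniformly at $t_0$, then $t_0\notin\cZ$. Conversely, if an interval $J\subset I\setminus\cZ$ contains one point at which memory is lost uniformly, then this happens at every point of $J$.
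\end{maintheorem}

Suppose that one starts from a temperature where each map satisfies (P) by itself, and moves $t$ inside $\cR$ with $s\notin\cE$ fixed. The first singularity then occurs exactly where loss of memory stops being uniform in the realization. Theorem~\ref{thm:C} is in the spirit of the complete analyticity of Dobrushin and Shlosman \cite{DS}.

\begin{remark}
The value $s=0$ belongs to $\cE$ whenever $\cZ\neq\emptyset$. We do not know whether other exceptional values occur in the examples below. Finiteness of the alphabet is used in an essential way in Proposition~\ref{prop:zeros}, and we make no claim for continuously distributed noise.
\end{remark}

\subsection*{Overview of the arguments}

The cones of \cite{CV,SSV} show that $\Delta_w$ is exponentially small in average. By an argument of Peres \cite{Pe}, the pressure is then holomorphic in $s$ near the segment $[0,s_0]$, for each real $t$.

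Suppose that $P(\cdot,s)$ is analytic near $t_0$ for a non-polar set of values of $s$. A separate analyticity argument, going back to Bernstein and Siciak \cite{Sic}, shows that $P$ is jointly holomorphic near $(t_0,0)$. All the Taylor coefficients of $P$ at $s=0$ are then holomorphic in \emph{one} disc.

The coefficient of $s^m$ involves the words with at most $m$ non-zero letters, and those with exactly $m$ such letters enter with positive weights. By induction on $m$, no $Z_w$ can vanish in that disc. Expanding in $s$ thus separates the rare regions by size, and regions of the same size cannot cancel. The individual tools are classical. Their combination is the new ingredient.

\section{Examples}\label{s.examples}

In the first two examples $M=\R/\Z$, $f_0(x)=2x$ and $\phi_i^t=-t\log f_i'$ is the geometric potential. Then $h_t=1$, $\nu_t$ is Lebesgue measure, $\lambda_t=2^{1-t}$ and
\[
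\lambda_t^{|w|}Z_w(t)=\int (f_w')^{1-t}\,dx .
\]

\subsection{Random Manneville--Pomeau maps}

Let $k=1$ and $f_1(x)=2x-\frac1{2\pi}\sin2\pi x$. Since $\alpha_0=1/2$ and $\alpha_1=1$, we have $\cR=\R\times[0,1)$.

The map $f_1$ is positively expansive and has the usual intermittent transition at $t=1$. Indeed, its pressure vanishes for $t\geqslant1$, because of the neutral fixed point and Ruelle's inequality. It is positive for $t<1$, because a first return map away from $0$ has expanding subsystems of dimension arbitrarily close to $1$.

Hence $P(\cdot,s)$ is $C^\infty$ on $\R$ for every $s<1$, but for $s\notin\cE$ it is not analytic at $t=1$.

\subsection{An interval of singularities}

Call an orientation preserving $C^2$ circle diffeomorphism $g$ \emph{north--south} if it has exactly two fixed points $N$ and $S$, with $g'(N)=e^{a}>1$ and $g'(S)=e^{-b}<1$. The points that stay near $N$ for $j$ of the first $n$ iterates form a set of length $\asymp e^{-ja}$, on which $(g^n)'\asymp e^{ja-(n-j)b}$. Summing over $j$ gives
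\[
\frac1n\log\int\bigl((g^n)'\bigr)^{1-t}dx\longrightarrow\max\{-ta,\,-(1-t)b\}.
\]
The limit has a corner at $t(g)=b/(a+b)$.

Let $f_1,f_2$ be north--south, with $S_1\neq N_2$, $S_2\neq N_1$ and $t(f_1)<t(f_2)$. For large $m$ and $l$, the map $f_2^l\circ f_1^m$ sends the complement of a small neighborhood of $N_1$ into a small neighborhood of $S_2$, with derivative $\asymp e^{-mb_1-lb_2}$. Its inverse behaves symmetrically. So it is north--south, with
\[
a=ma_1+la_2+O(1),\qquad b=mb_1+lb_2+O(1).
\]
The corners of these maps are dense in $[t(f_1),t(f_2)]$. By Corollary~\ref{cor}(1), this interval lies in $\cZ$.

Taking small time maps of vector fields, one can prescribe any compact interval in $(0,1)$ with $f_1,f_2$ as close to the identity as desired. Then (A) and (P) both hold for $0\leqslant t\leqslant1$ and $s\leqslant1/2$. For these $s$, outside $\cE$, the pressure is $C^\infty$ and analytic at no point of the prescribed interval. The conclusion persists under perturbations of $f_1$ and $f_2$. Diffeomorphisms with a sink are among the generators used in \cite[Section 3.3]{SSV}.

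\subsection{A singularity at infinite temperature}

Let $f_0$ be expanding, $f_1=\mathrm{id}$, $\phi_0=\phi_1=\psi_0=0$, and let $\psi_1$ be non-constant. Up to an additive constant, $\frac1n\log Z_{1^n}$ tends to $\max_xt\psi_1(x)$. Therefore $0\in\cZ$, and for $s\notin\cE$ the high temperature expansion does not represent the pressure.

\section{Preliminaries}\label{s.prelim}

We use \cite{Ran} for potential theory. Unless stated otherwise, discs are centered on the real axis.

\subsection{The two constants theorem}

Let $D$ be a disc, $J\subset D$ a real interval and $K\subset D$ a compact set. There is $\vartheta\in(0,1)$ such that every bounded holomorphic function $F$ on $D$ satisfies
\begin{equation}\label{eq:two}
\sup_K|F|\leqslant\bigl(\sup_J|F|\bigr)^{1-\vartheta}\bigl(\sup_D|F|\bigr)^{\vartheta}.
\end{equation}
If $J$ is the diameter and $K$ is a concentric disc, with ratio of radii $\rho$, one can take $\vartheta=\frac4\pi\arctan\rho$.

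\subsection{Zero-free families}

The following is the argument of Yang and Lee \cite{YL}.

\begin{lemma}\label{le:YL}
Consider pairs $(Y,\ell)$, where $\ell>0$ and $Y$ is holomorphic and zero-free on a disc $D$ with center $t_0$, and positive on its diameter. Assume that $|Y|\leqslant e^{C\ell}$ on $D$ and $Y(t_0)\geqslant e^{-C\ell}$, with $C$ fixed. Then the functions $\ell^{-1}\log Y$ are uniformly bounded on compact subsets of $D$. If a sequence of convex combinations of them converges on a real neighborhood of $t_0$, the limit is analytic at $t_0$.
\end{lemma}

\begin{proof}
The real parts are at most $C$ and the values at $t_0$ are bounded. Apply the Borel--Carath\'eodory inequality and then Vitali's theorem.
\end{proof}

\subsection{Propagation of analyticity}

The next lemma is a simple case of the cross theorem \cite{Sic}. We include its proof.

\begin{lemma}\label{le:cross}
Let $J$ be a compact interval and $V\subset\C$ a connected open set. Let $F:J\times V\to\C$ be bounded, continuous and holomorphic in the second variable. Assume that the set of $s\in V$ for which $F(\cdot,s)$ is analytic on a neighborhood of $J$ is not polar. Then $F$ extends holomorphically to a neighborhood of $J\times\{s_*\}$ in $\C^2$, for every $s_*\in V$.
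\end{lemma}

\begin{proof}
Take $J=[-1,1]$. The Chebyshev coefficients
\[
a_n(s)=\frac2\pi\int_0^\pi F(\cos\theta,s)\cos n\theta\,d\theta
\]
are holomorphic and uniformly bounded on $V$. If $F(\cdot,s)$ is analytic, they decay exponentially in $n$. A countable union of closed polar sets is polar. So for some $m\geqslant\sup_n\sup_V|a_n|$ the set
\[
E=\{s\in V:\ |a_n(s)|\leqslant me^{-n/m}\text{ for all }n\}
\]
is not polar. The functions $v_n=\frac1n\log(|a_n|/m)$ are subharmonic or identically $-\infty$. They satisfy $v_n\leqslant0$ on $V$ and $v_n\leqslant-1/m$ on $E$.

Let $B\subset V$ be a closed disc around $s_*$, and suppose that $\sup_Bv_n\to0$ along a subsequence. Let $v$ be the upper semicontinuous regularization of $\limsup v_n$ along that subsequence. It is subharmonic and non-positive, and $\max_Bv=0$ by Hartogs' lemma. Hence $v\equiv0$. By the Brelot--Cartan theorem, $\limsup v_n=0$ outside a polar set. This contradicts the bound on $E$.

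Thus $|a_n|\leqslant me^{-\delta n}$ on $B$ for some $\delta>0$ and all large $n$. The Chebyshev series of $F$ then converges uniformly on the product of $B$ with an ellipse around $J$.
\end{proof}

\section{Birkhoff cones and loss of memory in average}\label{s.cones}

Define $\widetilde\Delta_w$ by \eqref{eq:Delta}, with $\tZ$ in place of $Z$. Sections~\ref{s.smooth} and~\ref{s.uniform}, and the proof of Theorem~\ref{thm:B}, use only the properties listed in the next proposition. Besides these, they use that the $\cL_i(t)$ are entire families of bounded operators, and the two properties of the set $\cR$ noted after its definition.

\begin{proposition}\label{prop:S}
\begin{enumerate}
\item[(S1)] For $t\in I$, the operator $\cL_0(t)$ has an algebraically simple eigenvalue $\lambda_t>0$, and the rest of its spectrum lies in a smaller disc. Moreover $Z_w(t)\geqslant e^{-C|w|}$, locally uniformly in $t$.
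\item[(S2)] Each point of $\cR$ has a neighborhood on which, for some $C,c>0$ and all $n\geqslant2$,
\[
\sum_{|w|=n}p(s)^w\bigl(|\Delta_w(t)|+|\widetilde\Delta_w(t)|\bigr)\leqslant Ce^{-cn}.
\]
\item[(S3)] On $\cR$ one has $P=\lim\frac1n\E\log\tZ_w=\log\lambda_t+\lim\frac1n\E\log Z_w$.
\item[(S4)] $\tZ_w(t)=\int e^{t\xi}\,d\rho_w(\xi)$, where $\rho_w$ is a positive measure on $[-B|w|,B|w|]$ and $|\log\tZ_w(0)|\leqslant B(|w|+1)$, for a constant $B$.
\end{enumerate}
\end{proposition}

\begin{proof}
Property (S4) is clear. Fix $(t_0,s_0)\in\cR$. For a positive $C^1$ function $g$, put $\kappa(g)=\|Dg/g\|_\infty$ if (A) holds, and $\kappa(g)=\|Dg\|_\infty/\min g$ otherwise. In both cases $\Lambda_r=\{g>0:\kappa(g)\leqslant r\}$ is a convex cone, and $\max g\leqslant e^{\kappa(g)\diam M}\min g$. We have
\[
D\cL_ig(x)=\sum_{f_i(y)=x}e^{\phi_i^t(y)}\bigl(Dg(y)+g(y)D\phi_i^t(y)\bigr)Df_i(y)^{-1}.
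\]
In the first case this gives $\kappa(\cL_ig)\leqslant\alpha_i\kappa(g)+\mathrm{const}$. In the second case we also use $\max g\leqslant(1+\kappa(g)\diam M)\min g$, and get $\kappa(\cL_ig)\leqslant\alpha_i^*(t)\kappa(g)+\mathrm{const}$, as in \cite{SSV}. So there are positive constants $a_i,b$ such that, for $t$ near $t_0$,
\[
\kappa(\cL_ig)\leqslant a_i\kappa(g)+b,\qquad a_0<1,\qquad\sum_ip_i(s_0)\log a_i<0 .
\]

Let $\Theta_r$ be the Hilbert projective metric of $\Lambda_r$. We claim that for $1\leqslant r\leqslant A$ the $\Theta_r$-diameter of $\Lambda_{r-1}$ is bounded in terms of $A$. Take $g,g'\in\Lambda_{r-1}$ with minimum $1$. Both $g'$ and $|Dg'|$ are at most $E=Ae^{A\diam M}$. For $\eta=1/(E(A+1))$ we get
\[
\kappa(g-\eta g')\leqslant\frac{r-1+\eta E}{1-\eta E}\leqslant r .
\]
By symmetry, $\Theta_r(g,g')\leqslant2\log(1/\eta)$, as claimed.

Birkhoff's theorem (see \cite{Liv}) says that a linear map between cones does not expand the projective metrics. It contracts them by the factor $1-e^{-d}$ if its image has diameter $d$.

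For large $r$ we have $\cL_0\Lambda_r\subset\Lambda_{r-1}$. The cone $\Lambda_r\cup\{0\}$ is closed in $C^1$, has non-empty interior, and has bounded order intervals. Birkhoff's theorem therefore gives the spectral gap in the usual way \cite{Liv,CV}, with $h_t\in\Lambda_r$ and with $\nu_t$ a positive measure. Since $\cL_ih_t\geqslant\mathrm{const}\cdot h_t$, property (S1) follows.

Let $(g,\nu)$ be either $(h_t,\nu_t)$ or $(1,\vol)$. Choose $r_0$ so that $g$ and all the $\cL_ig$ lie in $\Lambda_{r_0-1}$. Given a word $u$ of length $n$, put $r_l=a_{u_l}r_{l-1}+b+1$. Then $\cL_{u_l}\Lambda_{r_{l-1}}\subset\Lambda_{r_l-1}$. So for each $A$ there is $\tau=\tau(A)<1$ such that
\begin{equation}\label{eq:contr}
\Theta_{r_n}(\cL_u\cL_ig,\cL_ug)\leqslant C\tau^{N_n},\qquad N_n=\#\{0\leqslant l<n:\ r_l\leqslant A\}.
\end{equation}
The left side bounds the oscillation of $\log(\cL_u\cL_ig/\cL_ug)$. The two quotients
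\[
\frac{\nu(\cL_u\cL_ig)}{\nu(\cL_ug)}\qquad\text{and}\qquad\frac{\nu(\cL_j\cL_u\cL_ig)}{\nu(\cL_j\cL_ug)}
\]
lie between the minimum and the maximum of $\cL_u\cL_ig/\cL_ug$. Hence $|\Delta_{iuj}|$ and $|\widetilde\Delta_{iuj}|$ are at most $C\tau^{N_n}$.

It remains to average $\tau^{N_n}$. Choose $\vep,\rho\in(0,1)$ with $\sum_ip_i(s)a_i^\vep\leqslant\rho$ for all $s$ near $s_0$. Then
\[
\E[r_{l+1}^\vep\mid r_l]\leqslant\rho\,r_l^\vep+b+1 .
\]
Fix $\rho_1\in(\rho,1)$ and $A$ with $b+1\leqslant(\rho_1-\rho)A^\vep$. Put $W_l=r_l^\vep+H$, where $H\geqslant1$ is so large that $\sqrt\tau\,(H+b+1)\leqslant H$. Then
\[
\E[W_{l+1}\mid r_l]\leqslant\frac{\rho_1A^\vep+H}{A^\vep+H}\,W_l\quad\text{if }r_l>A,
\qquad
\tau\,\E[W_{l+1}\mid r_l]\leqslant\sqrt\tau\,W_l\quad\text{if }r_l\leqslant A .
\]
So $\E[\tau^{N_n}W_n]$ decays exponentially, which proves (S2).

The moments $\E r_n^\vep$ are bounded, and the oscillation of $\log\cL_ug$ is at most $C\min\{r_n,n\}$. The mean of this oscillation is therefore $o(n)$. So the two averages in (S3) differ by $o(1)$. They converge by (S2), as explained at the beginning of the next section.
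\end{proof}

If all the $a_i$ are smaller than $1$, then the sequence $(r_l)$ is bounded uniformly in $u$. In that case \eqref{eq:contr} shows that memory is lost uniformly, as stated in Section~\ref{s.statements}.

\section{Smoothness of the pressure}\label{s.smooth}

Put $F_n(t,s)=\sum_{|w|=n}p(s)^w\log Z_w(t)$. This is a polynomial in $s$. Since $\sum_ip_i(s)=1$ for all complex $s$, we have, for $n\geqslant2$,
\[
U_n:=F_n-2F_{n-1}+F_{n-2}=\sum_{|w|=n}p(s)^w\Delta_w(t).
\]
By (S2), the differences $F_n-F_{n-1}$ converge on $\cR$, and $F_n/n$ has the same limit. The same holds for the functions $\widetilde F_n$ and $\widetilde U_n$ built from $\tZ$.

\begin{proposition}\label{prop:noise}
Let $J$ be a compact interval and $s_0>0$, with $J\times[0,s_0]\subset\cR$. There is a connected open set $V\subset\C$ containing $[0,s_0]$ such that $F_n-F_{n-1}$ converges uniformly on $J\times V$. The limit extends $P-\log\lambda_t$.
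\end{proposition}

\begin{proof}
By compactness, (S2) holds on $J\times[0,s_0]$ with fixed constants $C,c$. For $\sigma\in(0,s_0]$, all complex $s$ near $\sigma$ satisfy $|p_i(s)|\leqslant e^{c/2}p_i(\sigma)$ for every $i$. If $\sigma$ is small, this holds on the whole disc $|s|\leqslant\sigma$. These sets cover a neighborhood of $[0,s_0]$, and on each of them $|U_n|\leqslant Ce^{-cn/2}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Analyticity in $s$ follows from Proposition~\ref{prop:noise}. For the dependence on $t$, write $P=\widetilde F_1-\widetilde F_0+\sum_{n\geqslant2}\widetilde U_n$ and work near a point of $\cR$. Increase $B$ if necessary.

If $|w|\leqslant n$ and $|\operatorname{Im}t|\leqslant1/(Bn)$, then (S4) gives $\operatorname{Re}\tZ_w(t)\geqslant\cos(1)\,\tZ_w(\operatorname{Re}t)$. So $\widetilde U_n$ is holomorphic and bounded by $Cn$ on discs of radius $1/(Bn)$ around the real points under consideration. On the diameters of these discs it is at most $Ce^{-cn}$.

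By \eqref{eq:two}, $|\widetilde U_n|\leqslant Ce^{-c'n}$ on the discs of half that radius, for some $c'>0$. Cauchy's estimate gives
\[
\sum_n|\partial_t^m\widetilde U_n|\leqslant C\,m!\sum_n(2Bn)^me^{-c'n}\leqslant C_1^{m+1}(m!)^2 .\qedhere
\]
\end{proof}

\section{Griffiths singularities}\label{s.griffiths}

\subsection{Joint analyticity excludes zeros}

\begin{proposition}\label{prop:zeros}
Let $t_0\in I$. If $P$ extends holomorphically to a neighborhood of $(t_0,0)$ in $\C^2$, then $t_0\notin\cZ$.
\end{proposition}

\begin{proof}
By (S1) and analytic perturbation theory, we can choose a disc $D$ around $t_0$ and $\theta<1$ such that
\begin{equation}\label{eq:gap}
\|\lambda_t^{-l}\cL_0(t)^l-h_t\otimes\nu_t\|\leqslant C\theta^l\qquad\text{for }t\in D,\ l\geqslant0 .
\end{equation}
Shrinking $D$, we may also write $P-\log\lambda_t=\sum_mc_m(t)s^m$, where every $c_m$ is holomorphic on $D$. We shall prove that no $Z_w$ vanishes in $D$.

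\smallskip
\emph{The Taylor coefficients.}
Call a non-zero letter a \emph{defect}. Let $\|w\|$ be the number of defects of $w$, and let $q^w$ be the product of the $q_{w_j}$ over the defects. Write $v\preceq w$ if $v$ is obtained from $w$ by replacing some defects with $0$. For real $t$ put
\[
\Psi_w=\sum_{v\preceq w}(-1)^{\|w\|-\|v\|}\log Z_v .
\]
Then $F_n=\sum_{|w|=n}s^{\|w\|}q^w\Psi_w$. Indeed, the coefficient of $\log Z_v$ on the right is $s^{\|v\|}q^v(1-s)^{n-\|v\|}=p(s)^v$.

Since $Z_{0w}=Z_{w0}=Z_w$, the function $\Psi_w$ does not change when zeros are added at the ends of $w$. It vanishes if $w$ has no defects. Call $w$ \emph{reduced} if it begins and ends with a defect. A reduced word of length $l\leqslant n$ contributes $n-l+1$ times to $F_n$, and so exactly once to $F_n-F_{n-1}$. By Proposition~\ref{prop:noise}, for real $t\in D$,
\begin{equation}\label{eq:cm}
c_m(t)=\lim_{n\to\infty}\ \sum_{\substack{w\text{ reduced}\\ \|w\|=m,\ |w|\leqslant n}}q^w\,\Psi_w(t).
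\end{equation}

\smallskip
\emph{The induction.}
If $\|w\|=0$ then $Z_w=1$. Let $m\geqslant1$, and assume that $Z_v$ has no zero in $D$ whenever $\|v\|<m$. Fix a smaller concentric disc $D'$. The constants below may depend on $m$ and $D'$.

By \eqref{eq:gap}, the operators $\lambda_t^{-|u|}\cL_u(t)$ with $\|u\|\leqslant m$ are uniformly bounded on $D'$. Using \eqref{eq:gap} once more,
\begin{equation}\label{eq:factor}
|Z_{u0^lv}-Z_uZ_v|\leqslant C\theta^l\quad\text{on }D',\qquad\text{if }\|u\|,\|v\|\leqslant m .
\end{equation}
It follows that $|Z_v|$ is bounded below on $D'$, uniformly over all $v$ with $\|v\|<m$. To see this, argue by induction on $\|v\|$. Reduced words that contain a long run of zeros are handled by \eqref{eq:factor}, and only finitely many reduced words remain.

Now let $w=u0^lv$ be a reduced word with $m$ defects, where $0^l$ is a longest run of zeros. Suppose that $l\geqslant l_0$, with $l_0$ large. Both $u$ and $v$ contain a defect, so each has fewer than $m$. By \eqref{eq:factor} and the lower bound,
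\[
\frac{Z_{u'0^lv'}}{Z_{u'}Z_{v'}}=1+O(\theta^l)\quad\text{on }D',\qquad\text{for all }u'\preceq u,\ v'\preceq v .
\]
In particular $Z_w$ has no zero in $D'$. The alternating sum of a constant over $u'\preceq u$ vanishes, and so does the one over $v'\preceq v$. Hence, for real $t$,
\[
\Psi_w=\sum_{u'\preceq u,\ v'\preceq v}(-1)^{m-\|u'\|-\|v'\|}\log\frac{Z_{u'0^lv'}}{Z_{u'}Z_{v'}} .
\]
So $\Psi_w$ extends holomorphically to $D'$, where it is $O(\theta^l)$. There are at most $k^m(l+1)^m$ such words for each $l$. Their total contribution to \eqref{eq:cm} is therefore holomorphic on $D'$.

Let $\mathcal W$ be the finite set of the other reduced words with $m$ defects. For $w\in\mathcal W$, the function $\Psi_w-\log Z_w$ extends holomorphically to $D'$, by the induction hypothesis. Since $c_m$ is holomorphic, so is the extension of $\sum_{w\in\mathcal W}q^w\log Z_w$ from the real diameter. By the identity theorem, the meromorphic function
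\[
\sum_{w\in\mathcal W}q^w\,\frac{Z_w'}{Z_w}
\]
has no pole in $D'$. At a zero of any of these $Z_w$ it would have a positive residue, because all the $q^w$ are positive. So none of them vanishes in $D'$. As $D'$ was arbitrary, the induction is complete.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:B}}

If $t_0\notin\cZ$, then Lemma~\ref{le:YL} applies to the pairs $(Z_w,|w|)$, by (S1). Item (1) follows from (S3).

For item (2), consider the countably many pairs $(J,s_0)$, where $J$ is a compact interval with rational endpoints, $s_0>0$ is rational and $J\times[0,s_0]\subset\cR$. Let $E(J,s_0)$ be the set of $s\in[0,s_0]$ for which $P(\cdot,s)$ is analytic on a neighborhood of $J$. Define $\cE$ as the union of those sets $E(J,s_0)$ that are polar. Then $\cE$ is polar.

Let $(t_0,s)\in\cR$ with $s\notin\cE$, and suppose that $P(\cdot,s)$ is analytic at $t_0$. Then $s\in E(J,s_0)$ for some pair with $t_0$ in the interior of $J$, and this set is not polar. By Proposition~\ref{prop:noise} and Lemma~\ref{le:cross}, the pressure extends holomorphically to a neighborhood of $(t_0,0)$. Proposition~\ref{prop:zeros} gives $t_0\notin\cZ$. \qed

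\subsection{Proof of Corollary~\ref{cor}}

Item (1) is Lemma~\ref{le:YL}.

In item (2), the map $f_u$ is open, distance expanding for a compatible metric, and topologically exact. So $\frac1n\log\cL_u^n1$ converges uniformly to its topological pressure \cite{PU}. Now apply (1) to the powers of $u$.

For item (3), take $\phi_i=0$ for all $i$ and $\psi_0=0$. Let $\psi_1\geqslant0$ vanish outside $U$ and equal $1$ on $f_1(U)$. Then $h_t=1$, and $\nu=\nu_t$ is the measure of maximal entropy of $f_0$. It gives mass at least $\mathrm{const}\cdot r^{C}$ to every ball of small radius $r$. Put $Y_n=\int\cL_1^n1\,d\nu$. Backward orbits of points outside $U$ stay outside $U$, so
\[
\nu(M\setminus U)\,(\deg f_1)^n\leqslant Y_n(t)\leqslant(\deg f_1)^n\qquad\text{for }t\leqslant0 .
\]
The set $f_1^{n+1}(U)$ contains a ball of radius $e^{-C(n+1)}$. Hence
\[
Y_n(t)\geqslant e^{tn}\,\nu\bigl(f_1^{n+1}(U)\bigr)\geqslant e^{(t-C')n}.
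\]
The functions $\frac1n\log Y_n$ are equi-Lipschitz, so a subsequence converges. The limit is constant on $(-\infty,0]$ and unbounded on $\R$. It is therefore not analytic, and (1) applies. \qed

\section{Uniform loss of memory}\label{s.uniform}

We prove Theorem~\ref{thm:C}. By inclusion--exclusion,
\begin{equation}\label{eq:sum}
\log Z_w=\sum_{1\leqslant l\leqslant l'\leqslant|w|}\Delta_{w_l\dots w_{l'}} .
\end{equation}
This sum has at most $|w|$ terms of each length.

\subsection{Uniform loss of memory excludes zeros}

Assume that $|\Delta_w|\leqslant Ce^{-c|w|}$ for real $t$ near $t_0$, and put $\vep=c/20$. By \eqref{eq:sum} and the continuity of each $\Delta_w$, there is a disc $D_1$ around $t_0$ on whose diameter
\[
|\log Z_w-\log Z_w(t_0)|\leqslant\vep|w|\qquad\text{for all }w .
\]
For $w=iuj$ of length $n$, consider
\[
\Gamma_w=\frac{Z_wZ_u-Z_{iu}Z_{uj}}{Z_{iu}(t_0)\,Z_{uj}(t_0)} .
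\]
If $D_1$ is small, this function is holomorphic on $D_1$. For some $C_1\geqslant1$, it is bounded by $e^{C_1n}$ on $D_1$ and by $C_1e^{(2\vep-c)n}$ on the diameter. By \eqref{eq:two}, $|\Gamma_w|\leqslant C_1e^{(3\vep-c)n}$ on a smaller concentric disc $D_2$ that does not depend on $w$.

Choose $n_0\geqslant1$ such that
\[
C_1e^{(9\vep-c)n}\leqslant\tfrac12e^{-cn/4}\quad\text{for }n>n_0,\qquad\sum_{n>n_0}e^{-cn/4}\leqslant\vep .
\]
Then choose a concentric disc $D_3\subset D_2$ on which $Z_w\neq0$ and $|\Delta_w-\Delta_w(t_0)|\leqslant\vep/n_0$ whenever $|w|\leqslant n_0$.

We claim that $Z_w\neq0$ and $|\Delta_w|\leqslant e^{-c|w|/4}$ on $D_3$ whenever $|w|>n_0$. Assume this for words shorter than $n$, and let $w=iuj$ have length $n$. By \eqref{eq:sum}, $|\log Z_v-\log Z_v(t_0)|\leqslant3\vep|v|$ on $D_3$ for all $|v|<n$. Hence, on $D_3$,
\[
\Bigl|\frac{Z_wZ_u}{Z_{iu}Z_{uj}}-1\Bigr|\leqslant e^{6\vep n}|\Gamma_w|\leqslant\tfrac12e^{-cn/4}.
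\]
This proves the claim, and so $t_0\notin\cZ$.

\subsection{The converse}

The argument is of the type introduced by Penrose and Lebowitz \cite{PL}. The set of points of $J$ at which memory is lost uniformly is open. Let $t_0\in J$ lie in its closure. Since $t_0\notin\cZ$, Lemma~\ref{le:YL} gives a disc $D$ around $t_0$ on which every $\Delta_w$ is holomorphic and bounded by $C|w|$. This disc contains a real interval on which $|\Delta_w|\leqslant Ce^{-c|w|}$. By \eqref{eq:two}, memory is lost uniformly at $t_0$. Since $J$ is connected, the proof is complete. \qed

\section{Appendix A: The disordered pinning model}

Let $K$ be a probability distribution on $\{1,2,\dots\}$ with $K(n)\asymp n^{-\gamma}$, where $\gamma>1$, and let $b>0$. The letters are $0$ and $1$, with probabilities $1-s$ and $s$. For a word $w$ of length $n$ put
\[
\tZ_w(t)=\sum_{\tau\subset\{1,\dots,n\}}\ \prod_{\text{gaps }(x,y)}K(y-x)\ \prod_{x\in\tau}e^{t-bw_x}.
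\]
Here the \emph{gaps} are the intervals between consecutive points of $\{0\}\cup\tau\cup\{n+1\}$, and the points of $\tau$ are called \emph{contacts}. Let $\mathbf P_w$ be the corresponding probability measure on the sets $\tau$. In dynamical terms, this is a random potential over the piecewise affine intermittent map of Gaspard and Wang \cite{GW}.

The free energy $P(t,s)=\lim\frac1n\E\log\tZ_w$ exists by superadditivity. It vanishes for $t\leqslant t_c(s)$ and is positive for $t>t_c(s)$. By monotonicity and Jensen's inequality, $0\leqslant t_c(s)\leqslant bs$. In particular, the \emph{Griffiths phase} $[t_c(s),b]$ is a non-degenerate interval for every $s<1$.

\begin{maintheorem}\label{thm:pinning}
For every $s\in[0,1)$, the free energy $P(\cdot,s)$ is of Gevrey class $2$ on $(t_c(s),\infty)$ and real analytic on $(b,\infty)$. For all $s$ outside a polar set, it is analytic at no point of $[t_c(s),b]$.
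\end{maintheorem}

\begin{proof}
Put $\cR=\{(t,s):P(t,s)>0\}$, so that $I=(0,\infty)$. The function $P$ is non-increasing in $s$, and Step 2 shows that $\cR$ is open. We verify (S1)--(S4) and then compute $\cZ$. Property (S4) is clear.

\smallskip
\emph{Step 1: the operators.}
On $\ell^\infty(\{0,1,\dots\})$ define
\[
\cL_ig(0)=e^{t-bi}\sum_{j\geqslant0}K(j+1)g(j),\qquad\cL_ig(j+1)=g(j).
\]
These are rank one perturbations of an isometry. Outside the closed unit disc, the spectrum of $\cL_0$ consists of the roots of $e^t\sum_jK(j)\lambda^{-j}=1$. For $t>0$, the positive root $\lambda_t>1$ is simple and strictly dominates the others in modulus. Up to normalization,
\[
h_t(j)=\lambda_t^{-j},\qquad\nu_t(j)=\sum_{l\geqslant1}K(j+l)\lambda_t^{-l}.
\]
Since $\cL_1\geqslant e^{-b}\cL_0$, property (S1) holds.

Take a sequence $g\geqslant0$ with $g(0)>0$ that decays exponentially, and weights $\nu(j)\asymp K(j+1)$. Then $\nu(\cL_wg)$ is a sum over $\tau$ like $\tZ_w$. Only the factors of the first and last gaps change, and they change by bounded ratios. This applies to $g=h_t$ or $\delta_0$, to $\nu=\nu_t$ or $K(\cdot+1)$, and to their images under one operator $\cL_i$ or $\cL_j^*$. The choice $(\delta_0,K(\cdot+1))$ gives $\tZ_w$ itself. Property (S3) follows.

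Expand $Z_{iuj}Z_u-Z_{iu}Z_{uj}$ as a sum over pairs $\tau,\tau'\subset\{1,\dots,|u|\}$. The pairs with a common contact cancel, by exchanging $\tau$ and $\tau'$ after the first common contact. The same is true for $\tZ$. Hence
\begin{equation}\label{eq:replica}
|\Delta_{iuj}|+|\widetilde\Delta_{iuj}|\leqslant C\,\mathbf P_u^{\otimes2}(\tau\cap\tau'=\emptyset).
\end{equation}

\smallskip
\emph{Step 2: two replicas meet.}
This estimate is due to Giacomin and Toninelli \cite{GT}. We give a proof because we need it locally uniformly in $(t,s)$.

At a point of $\cR$, choose $N$ with $\E\log(e^{t-b}\tZ_w)>0$ for $|w|=N$. Then choose $\vep\in(0,1)$ with $\E(e^{t-b}\tZ_w)^{-\vep}<1$. These inequalities persist near the given point. Forcing contacts at the multiples of $N+1$ gives $\E\tZ_w^{-\vep}\leqslant Ce^{-\mu n}$ for $|w|=n$, with $\mu>0$. Since $K(n+1)\leqslant\tZ_w$ and $K\leqslant1$, it follows that
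\begin{equation}\label{eq:mu}
\E\bigl[K(n+1)/\tZ_w\bigr]\leqslant Ce^{-\mu n}.
\end{equation}

Condition on the endpoints of some given disjoint intervals being contacts, and use the independence of the letters. By \eqref{eq:mu}, the averaged probability that all these intervals are gaps is at most $\prod Ce^{-\mu l}$, where $l$ runs over their lengths. Let $G$ be the total length of the gaps longer than $L$. For large $L$,
\[
\E\,\mathbf E_w\,e^{\mu G/2}\leqslant\Bigl(1+\sum_{l>L}Ce^{-\mu l/2}\Bigr)^{n+1}\leqslant e^{\mu(n+1)/16}.
\]
So the event $G>n/4$ has exponentially small averaged probability.

Consider a disjoint pair $(\tau,\tau')$ in which both sets have $G\leqslant n/4$. Select a set $S$ of at least $n/(2L+2)$ sites, at mutual distances greater than $L$, that lie in no long gap of either set. Adding a subset $S'\subset S$ to both $\tau$ and $\tau'$ multiplies the weight of the pair by at least $\eta^{|S'|}$, where $\eta=\eta(L)>0$. The new pair has intersection exactly $S'$, and it arises in this way from at most $3^{|S'|}$ disjoint pairs. Summing over $S'$ with weights $3^{-|S'|}$, we find that these disjoint pairs have total probability at most $(1+\eta/3)^{-n/(2L+2)}$. Together with \eqref{eq:replica}, this proves (S2).

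If $t>b$, then $\tZ_w\geqslant\tZ_{1^n}$ grows exponentially. So \eqref{eq:mu} holds for each word without averaging, and the same argument shows that memory is lost uniformly. By Theorem~\ref{thm:C}, $\cZ\cap(b,\infty)=\emptyset$.

\smallskip
\emph{Step 3: the Lee--Yang set.}
Fix $t_0\in(0,b)$, and consider the words $w=1^m0^l1^m$ with $l=\lfloor\gamma\log m/\log\lambda_{t_0}\rfloor$. Among $r$ gaps of total length $n$, one has length at least $n/r$. So $K^{*r}(n)\leqslant Cr^{1+\gamma}K(n)$. For $t<b$, the total weight of crossing a distance $n$ with intermediate contacts only at letters $1$ is therefore $\asymp K(n)$. By the renewal theorem, the weight of crossing a distance $n$ inside the block of zeros is $\asymp\lambda_t^n$. Separating the sets $\tau$ that avoid the middle block from those that meet it, we obtain
\[
\tZ_w(t)\asymp m^{-\gamma}+m^{-2\gamma}\lambda_t^{\,l}\qquad\text{for real $t$ near }t_0 .
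\]
The function $Y_m=\lambda_t^{|w|}Z_w$ is comparable to $\tZ_w$ for real $t$. For complex $t$ near $t_0$, the formulas for $h_t$ and $\nu_t$ give $|Y_m(t)|\leqslant C\tZ_w(\operatorname{Re}t)$. Thus $\log|Y_m|/\log m$ is bounded above near $t_0$, and for real $t$ it converges to
\[
\gamma\max\Bigl\{-1,\ \frac{\log\lambda_t}{\log\lambda_{t_0}}-2\Bigr\}.
\]
This function has a corner at $t_0$. By Lemma~\ref{le:YL}, $t_0\in\cZ$.

Hence $\cZ=(0,b]$. The theorem now follows from the proofs of Theorems~\ref{thm:A} and~\ref{thm:B}. The point $t_c(s)$ is singular because $P$ vanishes to its left and not to its right.
\end{proof}

\section{Appendix B: Dilute Ising ferromagnets and spin glasses}

Let $d\geqslant2$, and give the edges of $\Z^d$ independent couplings $J_e$. With probability $1-s$ the coupling is $0$. Otherwise it is drawn from a fixed finitely supported law $q$ on $\R\setminus\{0\}$ with $q(1)>0$. The dilute ferromagnet corresponds to $q=\delta_1$, and the dilute $\pm J$ spin glass to $q=\frac12(\delta_1+\delta_{-1})$.

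Let $P(t,s)$ be the quenched free energy at inverse temperature $t$ in zero field. Let $t_c$ be the critical inverse temperature of the pure Ising model on $\Z^d$, and $p_c$ the bond percolation threshold. For $s<p_c$ all clusters are finite and $P(\cdot,s)$ is $C^\infty$. Griffiths' theorem concerns the dependence on the magnetic field in the ferromagnet. We know of no earlier proof in the temperature variable, or for a frustrated model of this kind.

\begin{maintheorem}\label{thm:Ising}
For all $s\in(0,p_c)$ outside a polar set, $P(\cdot,s)$ is real analytic at no point of $[t_c,\infty)$.
\end{maintheorem}

\begin{proof}
\emph{Step 1: reduction to zeros.}
Let $A$ be a finite connected subgraph of $\Z^d$ with non-zero couplings on its edges. Write $|A|$ for its number of edges and $v(A)$ for its number of vertices. Let $\partial A$ be the set of the other edges of $\Z^d$ that touch it, and let $q^A=\prod_{e\in A}q(J_e)$. Put
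\[
Z_A(t)=2^{-v(A)}\sum_\sigma\exp\Bigl(t\sum_{e=xy\in A}J_e\sigma_x\sigma_y\Bigr).
\]
Up to an additive constant, for $s<p_c$,
\[
P(t,s)=\sum_{A\ni0}s^{|A|}(1-s)^{|\partial A|}\,q^A\,\frac{\log Z_A(t)}{v(A)} .
\]
The last fraction is bounded for $t$ in a compact real interval, and $|\partial A|\leqslant2d(|A|+1)$. The size of a subcritical cluster has an exponential tail \cite[Theorem 6.75]{Grim}. As in Proposition~\ref{prop:noise} (and in \cite{Kes}), the series therefore converges uniformly for $s$ in a complex neighborhood of $[0,s_0]$, for each $s_0<p_c$.

Define $\cE$ as in the proof of Theorem~\ref{thm:B}. Suppose that $s\notin\cE$ and that $P(\cdot,s)$ is analytic at $t_0$. Since the set of points of analyticity is open, we may assume that $t_0>t_c$. By Lemma~\ref{le:cross}, all the Taylor coefficients of $P$ at $s=0$ are holomorphic in one disc $D$ around $t_0$.

The coefficient of $s^m$ is a finite linear combination of the $\log Z_A$ with $|A|\leqslant m$. Those with $|A|=m$ have positive coefficients. The residue argument of Proposition~\ref{prop:zeros} shows, by induction on $m$, that no $Z_A$ vanishes in $D$. We derive a contradiction using only couplings equal to $1$.

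\smallskip
\emph{Step 2: a normal family.}
Parallel paths were used to produce zeros by Sokal \cite{Sok}, and Montel's theorem is applied to ratios of partition functions in \cite{dB}. We combine the two ideas. Put $\zeta=\tanh t$, and shrink $D$ so that $\zeta$ is finite and avoids $0$ and $\pm1$.

For large $L$, let $n=\lceil(\tanh t_0)^{-L}\rceil$, which is much larger than $L$. Consider the following sets of lattice points:
\begin{align*}
B_1&=[0,n]^d,\\
B_2&=\bigl([0,2n+L]\times[-n-1,-1]\ \cup\ [n+L,2n+L]\times[-n-1,n]\bigr)\times[0,n]^{d-2}.
\end{align*}
Let $A$ consist of the edges inside $B_1$, the edges inside $B_2$, and the $n$ \emph{bridges} $[n,n+L]\times\{j\}\times\{0\}^{d-2}$, for $1\leqslant j\leqslant n$. Take $x=0\in B_1$ and $y=-e_2\in B_2$. The correlation $G_L=\langle\sigma_x\sigma_y\rangle_A$ is holomorphic on $D$.

One can join $x$ to $y$ by a new path of length $l=1$, or by one of length $l=3$ through $-e_1$ and $-e_1-e_2$. Adding such a path multiplies $Z_A$ by $(\cosh t)^l(1+\zeta^lG_L)$, which therefore has no zero in $D$. So the functions
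\[
\frac{G_L+\zeta^{-1}}{\zeta^{-1}-\zeta^{-3}}
\]
omit the values $0$ and $1$. Since $|G_L|\leqslant1$ on the real axis, Montel's theorem gives a subsequence of $(G_L)$ that converges to a holomorphic function on $D$.

\smallskip
\emph{Step 3: the limit is not holomorphic.}
For real $t$, the number $G_L$ is the probability that $x$ and $y$ are connected in the random-cluster model on $A$. Given the edges outside a bridge, the probability that all its edges are open is either $\zeta^L$ or $2\zeta^L/(1+\zeta^L)$. Hence $G_L\leqslant2n\zeta^L\to0$ for $t<t_0$.

For $t>t_0$, some bridge is open with probability at least $1-(1-\zeta^L)^n$, which tends to $1$. We now use the following known fact. For $t>t_c$, any two vertices of a cube are connected, in the random-cluster measure of that cube with free boundary conditions, with probability bounded below uniformly in the vertices and in the size of the cube. For $d\geqslant3$ this follows from \cite{Pis,Bod}. For $d=2$ it follows by duality from \cite{DRT} and the usual block argument.

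Given the bridges, the configurations in $B_1$ and $B_2$ dominate independent free ones. The set $B_2$ is a chain of boundedly many intersecting cubes of side $n$. By the FKG inequality, $x$ and $y$ are then connected to the two ends of the first open bridge with probability bounded below. So $\liminf_LG_L(t)>0$ for $t>t_0$.

The holomorphic limit from Step 2 thus vanishes to the left of $t_0$ and not to the right. This is the desired contradiction.
\end{proof}

\end{document}
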